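# The slightly supercritical contact process above four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sufficiently spread-out contact process in dimensions $d>4$ at infection rate $\lambda_c+\varepsilon$, with the range fixed and $\varepsilon$ small. On a torus with $V$ sites, we show that the mean extinction time is $\varepsilon^{-1}\exp(\Theta(\varepsilon^2V))$ as soon as $\varepsilon$ exceeds a constant multiple of $V^{-1/2}$.

On $\mathbb Z^d$, we show that the probability of dying out after time $t$ is of order $t^{-1}\exp(-\Theta(\varepsilon t))$, and that finite outbreaks have truncated mean size of order $\varepsilon^{-1}$ and correlation length of order $\varepsilon^{-1/2}$. Thus the supercritical exponents take their mean-field values $\nu_\parallel'=1$, $\gamma'=1$ and $\nu_\perp'=1/2$.

## 1. Introduction

The contact process was introduced by Harris [12] as a model for the spread of an infection. Its behavior at a fixed rate $\lambda$ above the critical value $\lambda_c$ is well understood. The block construction of Bezuidenhout and Grimmett [5] shows that the lifetime of a finite outbreak has an exponential tail (see [18, Part I]). In a large box, the infection persists for a time exponential in the volume [10, 20]; see [23] for other graphs. These results do not determine how the exponential rates vanish as $\lambda\downarrow\lambda_c$.

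In high dimensions, much is also known at and below $\lambda_c$. Barsky and Wu [3] and Sakai [21] proved that the subcritical susceptibility is of order $(\lambda_c-\lambda)^{-1}$, and precise critical asymptotics were obtained in [14, 15, 22]. Above $\lambda_c$, the results of [3, 21] show that the survival probability is of order $\lambda-\lambda_c$. They do not control the outbreaks that die out.

**The slightly supercritical problem:** Determine the extinction rates of the process at $\lambda=\lambda_c+\varepsilon$, uniformly as $\varepsilon\downarrow0$.

**Aim of this paper:** We solve this problem, up to constants, for the spread-out process in every dimension $d>4$. The problem has two forms.

**(1)** *Finite populations.* On the complete graph with $V$ vertices, the number of infected sites is a birth-and-death chain. The critical window has width $V^{-1/2}$ [7], and the exponential rate of the extinction time is $\log\lambda-1+1/\lambda\sim\varepsilon^2/2$ per site [2]. We obtain the order $\varepsilon^2V$ on high-dimensional tori, all the way down to $\varepsilon\asymp V^{-1/2}$.

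**(2)** *Supercritical exponents.* Mean-field theory predicts that the relaxation time and the truncated susceptibility both diverge like $1/\varepsilon$. The closest results we know concern unoriented percolation. Hutchcroft [16] treated finite clusters on a class of nonamenable graphs, and the recent papers [11, 24] treat slightly supercritical percolation on high-dimensional lattices. For the contact process, block arguments near the mean-field limit were used in [9], where the range tends to infinity. Here the range is fixed and $\varepsilon$ is arbitrarily small.

### 1.1. The contact process

Write $|x|$ for the $\ell^\infty$ norm. Let $D$ be a probability distribution on $\{x\in\mathbb Z^d:0<|x|\le L\}$ that is invariant under the lattice symmetries. Let $G$ be either $\mathbb Z^d$ or the torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ with $n>4L$. An infected site $x\in G$ recovers at rate $1$ and infects $x+e$ at rate $\lambda D(e)$.

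We write $\xi_t^A$ for the infected set started from $A$, and $\zeta^A=\inf\{t:\xi^A_t=\emptyset\}$ for the extinction time. The superscript is omitted when $A=\{0\}$. The law of the process is $\mathbf P_\lambda$. The critical value $\lambda_c$ is always that of $\mathbb Z^d$, and
$$\tau_t(x)=\mathbf P_{\lambda_c}(x\in\xi_t)$$
is the critical two-point function on $\mathbb Z^d$.

**Condition G (Gaussian critical behavior).** We have $d>4$, and:

- (G1) $\sup_x\tau_t(x)\le C(1+t)^{-d/2}$, and $\sum_x|x|^\alpha\tau_t(x)\le C_\alpha(1+t)^{\alpha/2}$ for every $\alpha\ge0$.
- (G2) As $t\to\infty$, the measures $\sum_x\tau_t(x)\delta_{x/\sqrt t}$ converge weakly to a positive multiple of a nondegenerate Gaussian law.
- (G3) $\mathbf P_{\lambda_c}(\zeta>t)\le C/t$.

**Theorem 1.1** ([14, 15, 22]). *Let $d>4$ and let $D$ be uniform on $\{0<|x|\le L\}$. There is $L_0(d)$ such that Condition G holds for all $L\ge L_0(d)$.*

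The first bound in (G1) and the limit (G2) follow from [15, Theorem 1.1]. The moment bounds are [22, Theorem 1.2], and (G3) follows from the convergence of $t\,\mathbf P_{\lambda_c}(\zeta>t)$ proved in [14].

## 2. Main results

We assume Condition G throughout. In this section $\lambda=\lambda_c+\varepsilon$ with $0<\varepsilon\le\varepsilon_0$. The positive constants $\varepsilon_0,C_0,c,C$ depend only on $d$ and $D$.

**Theorem 2.1.** *Consider the process on $\mathbb T_n$ with every site initially infected, and let $V=n^d$. If $\varepsilon^2V\ge C_0$, then*
$$\frac c\varepsilon\, e^{c\varepsilon^2V}\le\mathbf E_\lambda\big[\zeta^{\mathbb T_n}\big]\le\frac C\varepsilon\, e^{C\varepsilon^2V}.$$
*Moreover, $\mathbf P_\lambda(\zeta^{\mathbb T_n}\le t)\le C\varepsilon t\,e^{-c\varepsilon^2V}$ for all $t\ge1/\varepsilon$.*

By monotonicity in $\lambda$, the mean is $O(\sqrt V)$ when $\varepsilon^2V\le C_0$. So the extinction time leaves the scale $\sqrt V$ exactly when $\varepsilon\gg V^{-1/2}$.

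The remaining results concern $\mathbb Z^d$.

**Theorem 2.2.** *For all $t\ge1$,*
$$\frac ct\,e^{-C\varepsilon t}\le\mathbf P_\lambda(t<\zeta<\infty)\le\frac Ct\,e^{-c\varepsilon t}.$$

By duality, this probability is the amount by which the density at time $t$, started from all sites infected, exceeds the equilibrium density. The relaxation time is therefore of order $1/\varepsilon$.

**Theorem 2.3.** *For every $k\ge0$, with constants that also depend on $k$,*
$$c\,\varepsilon^{-1-k/2}\le\int_0^\infty\sum_x|x|^k\,\mathbf P_\lambda(x\in\xi_t,\ \zeta<\infty)\,dt\le C\varepsilon^{-1-k/2}.$$

The case $k=0$ says that $\gamma'=1$. The other cases show that the correlation length defined by any spatial moment is of order $\varepsilon^{-1/2}$.

**Theorem 2.4.** *Let $B_n=\{0,\dots,n-1\}^d$. For all $n\ge1/\varepsilon$,*
$$e^{-C\varepsilon^2n^d}\le\mathbf P_\lambda(\zeta^{B_n}<\infty)\le e^{-c\varepsilon^2n^d}.$$

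**Remark 1.** The probability in Theorem 2.4 equals the probability that $B_n$ is empty under the upper invariant measure. Its exponential rate is of order $\varepsilon^2$, although the density is of order $\varepsilon$. Such rates govern which product measures the upper invariant measure dominates; see Liggett and Steif [19].

**Remark 2.** We do not identify the constants. The proofs use only Condition G and need no further assumption on $L$. They would apply to the nearest-neighbor process in any dimension where that condition is verified.

## 3. Preliminaries

### 3.1. Notation

Constants $c,C$ may change from line to line. We put $V=|G|$, with $1/V=0$ on $\mathbb Z^d$. We always take $\varepsilon$ sufficiently small and $\varepsilon^2V$ sufficiently large, and $o(1)$ refers to the limit $\varepsilon\to0$, $\varepsilon^2V\to\infty$.

It is convenient to vary both rates. From now on we use the following laws.

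- Under $\mathbb P$, the infection rate is $(1+\varepsilon)\lambda_c$ and the recovery rate is $1-2\varepsilon$.
- Under $\mathbb P_\sigma$, where $0\le\sigma\le\varepsilon$, the infection rate is $\lambda_c$ and the recovery rate is $1-\sigma$.

Up to a time change by the factor $1-2\varepsilon$, the law $\mathbb P$ is $\mathbf P_\lambda$ with $\lambda=\lambda_c(1+\varepsilon)/(1-2\varepsilon)$. Since $\lambda-\lambda_c\asymp\varepsilon$, it suffices to prove the theorems for $\mathbb P$, with Theorem 2.4 proved for $n\ge c_0/\varepsilon$ and any fixed $c_0>0$. We write $\tau^G_t(x)=\mathbb P_0(x\in\xi_t)$ for the process on $G$.

### 3.2. The graphical construction

The process is built from a configuration $\omega$ of Poisson infection arrows and recovery marks [18]. A *path* is a right-continuous step function from a time interval to $G$ whose jumps lie in the support of $D$. It is *open* if it jumps only along arrows and meets no mark. An event is *increasing* if it is preserved by adding arrows and deleting marks.

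We use additivity, $\xi_t^{A\cup B}=\xi_t^A\cup\xi_t^B$, and duality, which says that the probability of $\{\xi_t^A\cap B\ne\emptyset\}$ is symmetric in $A$ and $B$. We also use the Harris and BK inequalities [6, 18], and the Mecke and Russo formulas for Poisson processes [17].

If extra marks are added at rate $\sigma$, an open path of duration $t$ stays open with probability $e^{-\sigma t}$. Hence
$$
\begin{aligned}
\mathbb P_\varepsilon(\xi_t^A\cap B\ne\emptyset)&\le e^{\varepsilon t}\,\mathbb P_0(\xi_t^A\cap B\ne\emptyset),\\
\mathbb P(\xi_t^A\cap B\ne\emptyset)&\le e^{3\varepsilon t}\,\mathbb P_0(\xi^A_{(1+\varepsilon)t}\cap B\ne\emptyset).
\end{aligned}\tag{3.1}
$$
The Markov property and the inequalities of Harris and Jensen give
$$\mathbb P(\zeta^A\le s+t)\ge\big(1-\mathbb P(\zeta>t)\big)^{\mathbb E|\xi_s^A|}.\tag{3.2}$$

For a path $\gamma$, let $\omega^\gamma$ be obtained from $\omega$ by adding the arrows of $\gamma$ and deleting the marks on $\gamma$. The next lemma holds for any law $P$ of the above type, even if the recovery rate varies in space and time.

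**Lemma 3.1.** *Let $\mathcal P$ be a measurable family of paths on $[0,t]$ that start in a finite set, and let $E$ be an event. Suppose that each $\gamma\in\mathcal P$ has an associated decreasing event $E_\gamma$ with $P(E_\gamma)\ge p$, on which $\omega^\gamma\in E$ almost surely. Then*
$$P(E)\ge p\,P(\text{some path in }\mathcal P\text{ is open}).$$

**Proof:** Let $\mu$ be the intensity measure of open paths. It gives a path with jumps $e_i$ at times $t_i$ the weight $\prod_i\lambda D(e_i)\,dt_i$, multiplied by the probability that the path meets no mark. Let $Z$ be the number of open paths in $\mathcal P$, which is almost surely finite. By the Mecke formula,
$$P(E,\ Z\ge1)=\int_{\mathcal P}\mathbb E_P\Big[\frac{\mathbf 1_E(\omega^\gamma)}{Z(\omega^\gamma)}\Big]\mu(d\gamma)\ge\int_{\mathcal P}\mathbb E_P\Big[\frac{\mathbf 1_{E_\gamma}(\omega)}{Z(\omega^\gamma)}\Big]\mu(d\gamma).$$
The function $1/Z(\omega^\gamma)$ is decreasing in $\omega$. By Harris's inequality, the right side is at least
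$$p\int_{\mathcal P}\mathbb E_P[1/Z(\omega^\gamma)]\,\mu(d\gamma)=p\,P(Z\ge1).\qquad\blacksquare$$

We will discard paths that jump too often. Let $M\ge4\lambda_ce^{L+1}+2$ and let $k\ge1$ be an integer. Consider paths of a fixed duration at most $k$, with one endpoint prescribed, and let $\Delta(\gamma)\in\mathbb Z^d$ be the sum of the jumps. Under all our laws,
$$\int e^{|\Delta(\gamma)|}\,\mathbf 1\{\gamma\text{ has at least }Mk\text{ jumps}\}\,\mu(d\gamma)\le\sum_{j\ge Mk}\frac{(2\lambda_ce^Lk)^j}{j!}\le e^{-Mk/2}.\tag{3.3}$$

### 3.3. Critical estimates on the torus

**Lemma 3.2.** *On $G=\mathbb Z^d$ and on $G=\mathbb T_n$,*
$$\mathbb E_0|\xi_t|\le C,\qquad\mathbb E_0|\xi_t|^2\le C(1+t),\qquad\mathbb P_0(\zeta>t)\le\frac Ct,$$
$$\sup_x\tau_t^G(x)\le C\big((1+t)^{-d/2}+V^{-1}\big).$$
*If $B\subseteq G$ has preimage $\tilde B$ in $\mathbb Z^d$, then*
$$\sum_{x\in B}\tau_t^G(x)\ge\sum_{x\in\tilde B}\tau_t(x)-Ct^2/V.$$

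**Proof:** We first work on $\mathbb Z^d$. Since $\tau_t\le\tau_{t/2}*\tau_{t/2}$, (G1) gives
$$\tau_t(x)\le2\|\tau_{t/2}\|_\infty\sum_{|y|\ge|x|/2}\tau_{t/2}(y)\le Cg_t(x),$$
where
$$g_t(x):=(1+t)^{-d/2}\Big(1+\frac{|x|}{\sqrt{1+t}}\Big)^{-d-1}.$$
In the same way, $\tau_t*D*\tau_t\le Cg_t$. Comparison with an integral shows that
$$\sum_{k\ne0}g_t(x+nk)\le Cn^{-d}\qquad\text{for }|x|\le n/2.\tag{3.4}$$

For $v\ne v'$, consider the last time at which open paths to $v$ and $v'$ agree. The BK inequality gives the tree-graph bound
$$\mathbb P_0(v,v'\in\xi_r)\le\lambda_c\int_0^r\sum_{w,w'}\tau_{r-s}(w)D(w'-w)\big[\tau_s(v-w)\tau_s(v'-w')+\tau_s(v-w')\tau_s(v'-w)\big]ds.$$
Therefore, for $x\ne0$,
$$\sum_v\mathbb P_0(v,v+x\in\xi_r)\le C\int_0^rg_s(x)\,ds.\tag{3.5}$$
Summing over $x$ bounds $\mathbb E_0|\xi_t|^2$. The other claims on $\mathbb Z^d$ are immediate from Condition G.

For the torus we use a covering coupling, as in [4, 13]. Define $\eta_t\subseteq\xi_t$ on $\mathbb Z^d$ by starting from $\{0\}$ and ignoring each arrow whose tip is congruent modulo $n$ to a different site already in $\eta$. Projection to $\mathbb T_n$ is injective on $\eta_t$, and the projected process is the contact process on $\mathbb T_n$. Together with (3.4), this proves the four upper bounds.

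An open path to a point of $\xi_t\setminus\eta_t$ first leaves $\eta$ along an arrow from some $v$ to $v+e$. At that time both $v$ and $v+e+nk$ are infected, for some $k\ne0$. Hence
$$\mathbb E_0|\xi_t\setminus\eta_t|\le C\int_0^t\sum_{k\ne0}\sum_{v,e}D(e)\,\mathbb P_0(v,v+e+nk\in\xi_r)\,dr\le\frac{Ct^2}V,$$
by (3.5) and (3.4). This proves the last claim. $\blacksquare$

Applying Lemma 3.2 and (3.1) at time $t\wedge\varepsilon^{-1}$, we obtain
$$\mathbb P(\zeta>t)\le C(\varepsilon+1/t).\tag{3.6}$$

## 4. Proof of Theorem 2.1

Let $K\ge2$ be a constant to be chosen, and put
$$T=K/\varepsilon,\qquad R=\lceil\sqrt T\,\rceil.$$
Until $K$ is fixed in Proposition 4.1, the constants $c,C$ do not depend on it.

We divide $G$ into *blocks*. On $\mathbb Z^d$ these are the cubes $Rx+B_R$. On $\mathbb T_n$ with $n\ge R$, we cut each coordinate circle into arcs with lengths in $[R,2R]$ and take products. If $n<R$, the whole torus is one block. Write $Q\sim Q'$ if two blocks are equal or share a face.

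Let $V_0$ be the smallest block volume. Then $V_0\asymp R^d\wedge V$, and all block volumes lie in $[V_0,2^dV_0]$. Since $d>4$, we have $\varepsilon^2V_0\to\infty$.

Suppose that $Q\sim Q'$ and $\operatorname{dist}(y,Q)\le R$. The preimage of $Q'-y$ contains a cube of side $R$ inside $[-5R,5R]^d$. By (G2) and Lemma 3.2, there is $c_1>0$, independent of $K$, such that
$$\sum_{z\in Q'}\tau_r^G(z-y)\ge c_1\qquad\text{for }T/2\le r\le4T.\tag{4.1}$$

Counting the infected sites in a block would give too much credit to dense clumps, whose descendants overlap. We instead define the *weight* of a finite set $A$ in a block $Q$ by
$$F_Q(A)=\frac1T\int_T^{2T}\mathbb E_0|\xi_s^A\cap Q|\,ds.$$
The weight is increasing and subadditive in $A$. Lemma 3.2 and duality give the first two of the bounds
$$\sum_QF_Q(\{x\})\le C,\qquad F_Q(A)\le\frac{CV_0}T,\qquad F_Q(Q)\ge\frac{cV_0}T.\tag{4.2}$$
For the third, note that for $y\in Q$ and $s\in[T,2T]$, duality, (4.1) and the Cauchy–Schwarz inequality give $\mathbb P_0(y\in\xi_s^Q)\ge c_1^2/\mathbb E_0|\xi_s|^2\ge c/T$.

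The proof rests on two propositions. The first says that weight grows and spreads in expectation, whatever the shape of $A$. The second converts this into an exponential bound.

**Proposition 4.1.** *There are constants $K\ge2$ and $\delta>0$ such that, with $H=\delta V_0/T$, we have $F_Q(Q)\ge H$ for all $Q$ and the following holds. If $Q\sim Q'$, $h\in[T^{-2d},H]$ and $F_Q(A)\ge h$, then*
$$\mathbb E_\varepsilon F_{Q'}(\xi_{2T}^A)\ge4h.$$

**Proposition 4.2.** *There is $c_2>0$ such that, with $a=c_2\varepsilon$, for every finite $A$ and every collection $\mathcal S$ of blocks,*
$$\mathbb E\exp\Big(-a\sum_{Q\in\mathcal S}F_Q(\xi^A_{2T})\Big)\le\exp\Big(-a\sum_{Q\in\mathcal S}\mathbb E_\varepsilon F_Q(\xi^A_{2T})\Big).$$

**Proof of Proposition 4.1:** We lower the recovery rate near $Q$ and show that a typical connection has pivotal points for a total time of order $T$. As in [1, 3], the obstruction comes from loops. We exclude them path by path, using Lemma 3.1.

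By (4.2), deleting one point changes $F_Q$ by at most $C$. Since $H\to\infty$, we may pass to a subset of $A$ and assume that $h\le F_Q(A)\le2H$. Put
$$u(y,s)=\mathbb P_0(y\in\xi_s^A)\le C/s.$$
Let $\ell=T^{1/4}$, let $Q^+$ be the $\ell$-neighborhood of $Q$, and let $\Lambda=Q^+\times[T-\ell,2T]$. We write $\int_\Lambda$ for a sum over space and an integral over time. Then
$$\int_\Lambda u\le2HT+o(V_0)\le3\delta V_0.\tag{4.3}$$

For $0\le\sigma\le\varepsilon$, let $\mathbb P^*_\sigma$ have infection rate $\lambda_c$, and recovery rate $1-\sigma$ in $\Lambda$ and $1$ elsewhere. By monotonicity and the Markov property,
$$\mathbb E_\varepsilon F_{Q'}(\xi^A_{2T})\ge\frac1T\int_{3T}^{4T}\mathbb E^*_\varepsilon|\xi_t^A\cap Q'|\,dt.\tag{4.4}$$

*Step 1: the density stays small.* We claim that if $\delta$ is small in terms of $K$, then
$$\mathbb P^*_\sigma(x\in\xi_t^A)\le C/T\qquad\text{for }x\in G,\ T/2\le t\le4T.\tag{4.5}$$
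Adding marks at rate $\sigma$ in $\Lambda$ turns $\mathbb P^*_\sigma$ into $\mathbb P_0$. If this destroys the connection to $(x,t)$, consider the first added mark on a previously open path. The Mecke formula and (3.1) give
$$\mathbb P^*_\sigma(x\in\xi_t^A)\le u(x,t)+\varepsilon\int_{T-\ell}^{2T}\mathbf 1_{\{s\le t\}}\sum_{y\in Q^+}u(y,s)\,e^{\varepsilon(t-s)}\tau^G_{t-s}(x-y)\,ds.$$
Since $u\le C/T$ at these times, the first term and the range $t-s\le1/\varepsilon$ contribute at most $C/T$. By Lemma 3.2 and (4.3), the remaining range contributes at most
$$C\varepsilon e^{4K}\big(\varepsilon^{d/2}+V^{-1}\big)\delta V_0\le Ce^{4K}K^{1+d/2}\,\delta/T.$$
This is at most $1/T$ for small $\delta$, which proves (4.5).

*Step 2: restricting to tame paths.* Let $\mathcal P_1(y,s)$ be the family of paths from $A\times\{0\}$ to $(y,s)$ with at most $Mk$ jumps in $(s-k,s]$ for every integer $k\ge1$. Let $\tilde u(y,s)$ be the $\mathbb P_0$-probability that one of them is open.

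Given an open path to $(y,s)\in Q\times[T,2T]$, let $J(k)$ be its number of jumps in $(s-k,s]$. Choose an integer $k\ge0$ maximizing $J(k)-Mk$. Then $J(k)\ge Mk$, and if $k\le s$, the restriction of the path to $[0,s-k]$ belongs to one of the families $\mathcal P_1$.

Let $\pi_0=\delta_0$. For $k\ge1$, let $\pi_k(x)$ be the $\mu$-measure of paths of duration $k$ with a prescribed endpoint, at least $Mk$ jumps, and $\Delta=x$. We use (3.3) to discard the cases $k>\ell$ and $|x|>\ell$, and obtain
$$u(y,s)\le\sum_{0\le k\le\ell}\ \sum_{|x|\le\ell}\pi_k(x)\,\tilde u(y-x,s-k)+Ce^{-\ell}.$$
The total mass of the $\pi_k$ is at most $2$, and $V_0e^{-\ell}=o(T^{-2d})$. Integration over $Q\times[T,2T]$ therefore yields
$$\int_\Lambda\tilde u\ge Th/3.\tag{4.6}$$

Now fix $t\in[3T,4T]$. For $(y,s)\in\Lambda$, let $\mathcal P_2(y,s,z)$ be the family of paths from $(y,s)$ to $(z,t)$ that have no jump in $[s,s+1]$ and at most $Mk$ jumps in $[s+1,s+1+k]$ for every integer $k\ge1$. Let $v(y,s,z)$ be the $\mathbb P_0$-probability that one of them is open. By (4.1), (3.3) and Lemma 3.2,
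$$\sum_{z\in Q'}v(y,s,z)\ge e^{-1}\Big(c_1-C\sum_{k\ge1}e^{-Mk/2}\Big)\ge\frac{c_1}4,\tag{4.7}$$
once $M$ is large. We fix such an $M$, independently of $K$.

*Step 3: gluing at a pivotal point.* Let $\mathrm{Piv}(y,s,z)$ be the event that $z\in\xi_t^A$ and every open path from $A\times\{0\}$ to $(z,t)$ passes through $(y,s)$. We claim that, for $(y,s)\in\Lambda$,
$$\mathbb P_\sigma^*\big(\mathrm{Piv}(y,s,z)\big)\ge c\,\tilde u(y,s)\,v(y,s,z).\tag{4.8}$$

Let $\mathcal P$ consist of the concatenations of a path in $\mathcal P_1(y,s)$ with a path in $\mathcal P_2(y,s,z)$. By independence and monotonicity, some path in $\mathcal P$ is open with probability at least $\tilde uv$.

Fix $\gamma\in\mathcal P$. For $i\ge0$ and $j\ge1$, set
$$I_i=[s-i-1,s-i]\cap[0,s],\qquad I_j'=[s+j,s+j+1]\cap[s,t].$$
The bounds on the numbers of jumps imply that
$$\sum_{i<k}|\gamma(I_i)|\le(M+1)k,\qquad\sum_{j\le k}|\gamma(I'_j)|\le(M+1)k.\tag{4.9}$$
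Let $E_\gamma$ be the decreasing event that $\omega$ contains none of the following:

- (a) an arrow into $y$ during $[s,s+1]$;
- (b) an open path from $A\times\{0\}$ to $\{x'\}\times I'_j$, for some $j$ and $x'\in\gamma(I'_j)$;
- (c) an open path from $\{x\}\times I_i$ to $\{x'\}\times I_j'$, for some $i,j$, $x\in\gamma(I_i)$ and $x'\in\gamma(I'_j)$.

We check that $\omega^\gamma\in\mathrm{Piv}(y,s,z)$ on $E_\gamma$. Suppose that $\gamma'$ is open in $\omega^\gamma$, joins $A\times\{0\}$ to $(z,t)$, and has $\gamma'(s)\ne y$. Let $[s_1,s_2)$ be the maximal interval containing $s$ on which $\gamma'\ne\gamma$. During $[s_1,s_2]$, the path $\gamma'$ uses no arrow of $\gamma$, so it is almost surely open there in $\omega$. If $s_1>0$, this open piece extends slightly backwards to a point of $\gamma$. Thus (a) occurs if $s_2\le s+1$. Otherwise (b) occurs if $s_1=0$, and (c) occurs if $s_1>0$.

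It remains to bound $\mathbb P^*_\sigma(E_\gamma)$ from below. By Harris's inequality, requiring in addition that a time segment of length at most one has no mark costs a factor of at most $e$. Hence each individual event in (b) has probability at most $C/T$, by (4.5). By (4.9), these probabilities sum to at most $C$.

Similarly, (3.1) and Lemma 3.2 show that each individual event in (c) has probability at most
$$Ce^{\varepsilon(i+j)}\big((i+j)^{-d/2}+V^{-1}\big).$$
By (4.9), at most $(M+1)^2k^2$ of them have $i+j\le k$. Their probabilities therefore sum to at most
$$C\sum_{k\in\{1,2,4,\dots\},\ k\le8T}k^2e^{\varepsilon k}\big(k^{-d/2}+V^{-1}\big)\le C+Ce^{8K}\Big(\varepsilon^{d/2-2}+\frac{T^2}V\Big)=C+o(1),$$
where we used $d>4$.

Each individual event in (a)–(c) also has probability at most $1-c$. This is clear for (a) and (b). An event in (c) fails if no arrow leaves $x$ during $I_i$ or the following unit of time, and $x$ has a mark in that following unit. Harris's inequality now gives $\mathbb P^*_\sigma(E_\gamma)\ge c$, and (4.8) follows from Lemma 3.1.

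*Step 4: conclusion.* Russo's formula and (4.6)–(4.8) give
$$\frac d{d\sigma}\mathbb E^*_\sigma|\xi_t^A\cap Q'|=\int_\Lambda\sum_{z\in Q'}\mathbb P^*_\sigma\big(\mathrm{Piv}(y,s,z)\big)\ge cTh.$$
Integrating over $\sigma\in[0,\varepsilon]$ and using (4.4), we get $\mathbb E_\varepsilon F_{Q'}(\xi^A_{2T})\ge cKh$, with $c$ independent of $K$. Choose $K$ so that $cK\ge4$. Then choose $\delta$ small enough for Step 1, and so that (4.2) gives $F_Q(Q)\ge H$. $\blacksquare$

From now on $K$ and $\delta$ are fixed, and constants may depend on them.

**Proof of Proposition 4.2:** For finite $B$ and $0\le t\le2T$, let
$$\Phi_t(B)=a\sum_{Q\in\mathcal S}\mathbb E_\varepsilon F_Q(\xi_t^B).$$
By subadditivity, (4.2) and (3.1),
$$0\le\Phi_t(B\cup\{x\})-\Phi_t(B)\le Ca\,\mathbb E_\varepsilon|\xi_t|\le\varepsilon,$$
provided $c_2$ is small.

Write $\Delta^+_y=\Phi_t(B\cup\{y\})-\Phi_t(B)$ and $\Delta^-_x=\Phi_t(B)-\Phi_t(B\setminus\{x\})$, and put $D(B,y)=\sum_{x\in B}D(y-x)$. For $0\le w\le\varepsilon$ we have
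$$(1+\varepsilon)(1-e^{-w})\ge w,\qquad(1-2\varepsilon)(e^w-1)\le(1-\varepsilon)w.$$
So the generator $\mathcal A$ of $\mathbb P$ satisfies
$$
\begin{aligned}
e^{\Phi_t(B)}\mathcal Ae^{-\Phi_t}(B)&=-(1+\varepsilon)\lambda_c\sum_{y\notin B}D(B,y)\big(1-e^{-\Delta_y^+}\big)+(1-2\varepsilon)\sum_{x\in B}\big(e^{\Delta_x^-}-1\big)\\
&\le-\lambda_c\sum_{y\notin B}D(B,y)\Delta_y^++(1-\varepsilon)\sum_{x\in B}\Delta_x^-\\
&=-\partial_t\Phi_t(B).
\end{aligned}
$$
The last step is the backward equation for $\mathbb P_\varepsilon$. It follows that $\exp(-\Phi_{2T-t}(\xi_t^A))$ is a bounded supermartingale under $\mathbb P$. Comparing its expectations at $t=0$ and $t=2T$ proves the claim. $\blacksquare$

Call a block *$h$-good* for $A$ if $F_Q(A)\ge h$. Let $h\in[T^{-2d},H]$, and let $\mathcal S$ be a finite collection of blocks, each equal or adjacent to a block that is $h$-good for $A$. The two propositions and Markov's inequality give
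$$\mathbb P\big(\text{no block of }\mathcal S\text{ is }2h\text{-good for }\xi^A_{2T}\big)\le e^{-2ah|\mathcal S|}.\tag{4.10}$$
This joint bound is enough for the classical contour argument for oriented percolation [8], even though different blocks are dependent.

Let $(Q_i)_{i\in I}$ be distinct blocks indexed by an interval $I\supseteq\{1,\dots,N\}$, with $Q_i\sim Q_{i+1}$. Suppose that $Q_1,\dots,Q_N$ are $h$-good for $A$. Call $(i,j)\in I\times\mathbb Z_{\ge0}$ *good* if $Q_i$ is $h$-good for $\xi^A_{2Tj}$. Let $W$ be the set of sites reachable from $\{1,\dots,N\}\times\{0\}$ through good sites, using steps $(i,j)\to(i',j+1)$ with $|i-i'|\le1$. If $W$ meets row $m$, then $\zeta^A>2Tm$.

**Lemma 4.3.** *Suppose that $h\in[T^{-2d},H]$ and $q:=e^{-2ah}\le8^{-30}$.*

*(a) If $I=\{1,\dots,N\}$, then $\mathbb P(W\text{ misses row }m)\le m\,q^{N/30}$.*

*(b) If $I=\mathbb Z$, then $\mathbb P(W\text{ is finite and meets row }m)\le q^{(N+m)/30}$ for all $m\ge0$.*

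**Proof:** Call $(i,j)$ *defective* if it is not good but some $(i',j-1)$ with $|i'-i|\le1$ is good. Applying (4.10) row by row shows that any $k$ given sites are all defective with probability at most $q^k$.

Suppose that $W$ is finite, and cover each of its sites by a closed unit square. Traverse the outer boundary of their union clockwise, omitting the bottom side. This gives a walk $\Gamma$ along distinct unit segments, each with a square of $W$ on its right and a square outside $W$ on its left.

In case (b), let $\Gamma'=\Gamma$. This walk has a fixed starting point and length at least $N+m$. In case (a), let $\Gamma'$ be the part of $\Gamma$ that ends at its first visit to the right wall of the strip and begins at the preceding visit to the left wall. This walk has length at least $N$. If $W$ misses row $m$, it has at most $m$ possible starting points.

The site above each rightward step of $\Gamma'$ is defective. Whenever two vertical steps are consecutive, the site outside $W$ next to the upper one is also defective. Suppose that there are $r$ rightward steps and $w$ such pairs. There are fewer than $r$ leftward steps, and so at most $2r$ maximal vertical runs. The length of $\Gamma'$ is therefore at most $5(r+w)$. Each defective site is counted at most three times.

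It follows that a walk of length $k$ determines at least $k/15$ defective sites. For a given starting point, the probability of a walk of length at least $k_0\ge1$ is at most
$$\sum_{k\ge k_0}4^kq^{k/15}\le q^{k_0/30}.$$
Both claims follow. $\blacksquare$

**Completing the proof of Theorem 2.1:** The $N\ge2^{-d}V/V_0$ blocks of the torus form a grid. List them so that consecutive blocks are adjacent. Initially all of them are $H$-good.

Since $aH\asymp\varepsilon^2V_0\to\infty$, Lemma 4.3(a) applies with $h=H$ and gives
$$\mathbb P(\zeta^{\mathbb T_n}\le2Tm)\le m\,e^{-aHN/15}\le m\,e^{-c\varepsilon^2V}.$$
This is the stated probability bound, and it implies the lower bound on the mean.

For the upper bound, duality and (3.6) give $\mathbb E|\xi^A_{1/\varepsilon}|\le C\varepsilon V$ for every $A$. By (3.2) and (3.6),
$$\mathbb P(\zeta^A\le2/\varepsilon)\ge(1-C\varepsilon)^{C\varepsilon V}\ge e^{-C'\varepsilon^2V}.$$
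The Markov property now gives $\mathbb E\zeta^{\mathbb T_n}\le2\varepsilon^{-1}e^{C'\varepsilon^2V}$. $\blacksquare$

## 5. Proof of Theorem 2.2

In the rest of the paper, $G=\mathbb Z^d$. The lower bound comes from the following lemma.

**Lemma 5.1.** *Let $t\ge1$, and let $\mathcal P$ be a measurable family of paths on $[0,t]$ that start at the origin and have at most $M\lceil t\rceil$ jumps. Then, with $C$ depending on $M$,*
$$\mathbb P(\text{some path in }\mathcal P\text{ is open},\ \zeta<\infty)\ge e^{-C\varepsilon t}\,\mathbb P(\text{some path in }\mathcal P\text{ is open}).$$

**Proof:** Cut $[0,t]$ into $\lceil t\rceil$ intervals of length at most one. For $\gamma\in\mathcal P$, let $E_\gamma$ be the event that no infinite open path starts in $\{x\}\times I$, for any of these intervals $I$ and any $x\in\gamma(I)$.

There are at most $(M+1)\lceil t\rceil$ such segments. Each starts an infinite open path with probability at most $e\,\mathbb P(\zeta=\infty)\le C\varepsilon$. Harris's inequality gives $\mathbb P(E_\gamma)\ge e^{-C\varepsilon t}$.

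An infinite path from the origin that is open in $\omega^\gamma$ is open in $\omega$ from its last contact with $\gamma$ onwards. So $\zeta(\omega^\gamma)<\infty$ on $E_\gamma$, and Lemma 3.1 applies. $\blacksquare$

By (G2) and the bound $\mathbb E_0|\xi_t|\ge e^{-t}$, we have $\inf_t\mathbb E_0|\xi_t|>0$. Lemma 3.2 and the Cauchy–Schwarz inequality then give $\mathbb P(\zeta>t)\ge\mathbb P_0(\zeta>t)\ge c/t$ for $t\ge1$.

Choose $M$ so that $e^{-Mt/2}\le c/(2t)$ for all $t\ge1$. By (3.3), with probability at least $c/(2t)$ there is an open path from the origin on $[0,t]$ with at most $M\lceil t\rceil$ jumps. Lemma 5.1 now gives the lower bound in Theorem 2.2.

For the upper bound, we need to start the block construction from an arbitrary configuration in time $O(1/\varepsilon)$. Define $h_0$ by $e^{-2ah_0}=8^{-30}$. Then $h_0\asymp1/\varepsilon$ and $h_0=o(H)$.

**Proposition 5.2.** *There are constants $c_3>0$ and $j_0\in\mathbb N$ such that, for every finite $A$, with $\mathbb P$-probability at least $c_3$ the set $\xi^A_{2Tj_0}$ is empty or has an $h_0$-good block.*

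**Proof:** Consider the total weight
$$X(A)=\sum_QF_Q(A)=\frac1T\int_T^{2T}\mathbb E_0|\xi_s^A|\,ds.$$
There is $s'\in[T,3T/2]$ with $\mathbb E_0|\xi^A_{s'}|\le2X(A)$. For $s=s'/(1+\varepsilon)$, (3.1) gives
$$\mathbb E|\xi_s^A|\le CX(A).\tag{5.1}$$
If $X(A)\le2/\varepsilon$, then (3.2), (3.6) and (5.1) show that $\xi^A_{2T}=\emptyset$ with probability at least $c$.

Otherwise we pass to a subset of $A$ with $1/\varepsilon\le X(A)\le2/\varepsilon$, and choose $s$ for this subset. By monotonicity, it is enough to produce a good block from the subset.

We first show that blocks with $F_Q(A)<T^{-2d}$ carry little weight. By (G1),
$$F_Q(\{x\})\le C_\alpha\big(1+\operatorname{dist}(x,Q)/R\big)^{-\alpha}\quad\text{for every }\alpha\ge0.$$
The total weight of these blocks is therefore at most
$$T^{-d}\sum_Q\sqrt{F_Q(A)}\le T^{-d}\sum_{x\in A}\sum_Q\sqrt{F_Q(\{x\})}\le CT^{-d}|A|.$$
By (4.1), each block that meets $A$ has weight at least $c_1$. Hence $|A|\le R^dX(A)/c_1$, and the last display is $o(X(A))$.

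Apply Proposition 4.1 to each remaining block, with $Q'=Q$ and $h=F_Q(A)\le2/\varepsilon\le H$. This gives $\mathbb E_\varepsilon X(\xi^A_{2T})\ge2/\varepsilon$. By Proposition 4.2,
$$\mathbb P\big(X(\xi^A_{2T})\ge1/\varepsilon\big)\ge1-e^{-c_2}=:3p.\tag{5.2}$$

Next we show that this weight lies mostly in a bounded number of blocks. For $y\in\xi_s^A$, let $\Xi_y$ be the set of descendants of $(y,s)$ at time $2T$. Call $y$ an *ancestor* if $\Xi_y\ne\emptyset$. By (3.6) and (5.1), the expected number of ancestors is at most $C$. For $B\ge1$, put
$$Y=\sum_{y\in\xi_s^A}\ \sum_{Q:\,\operatorname{dist}(y,Q)>BR}F_Q(\Xi_y).$$
The second moment bound in (G1), together with (3.1) and (5.1), gives $\mathbb EY\le C/(B^2\varepsilon)$.

Take $B$ to be a large constant. With probability at least $p$, the event in (5.2) occurs, there are at most $B$ ancestors, and $Y\le1/(2\varepsilon)$. By subadditivity, the blocks farther than $BR$ from all ancestors have total weight at most $Y$. There are at most $B(2B+3)^d$ other blocks, so one of them has weight at least $c/\varepsilon$.

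Finally, apply (4.10) repeatedly to this single block. Each application doubles the lower bound on its weight, with conditional probability at least $1-e^{-2ac/\varepsilon}\ge c'$. A bounded number of doublings reaches $h_0$. $\blacksquare$

**Completing the proof of Theorem 2.2:** Start from a finite set $A$, and measure time in steps of length $2T$. We use a restart argument. Each round begins by waiting $j_0$ steps, after which there are three cases.

- If the process is extinct, the round succeeds.
- If it is alive but has no $h_0$-good block, the round fails.
- Otherwise, choose an $h_0$-good block and grow $W$ from it along a straight line of blocks. The round succeeds if $W$ is infinite. If not, it fails at the first row that $W$ misses.

After each failure we begin a new round.

By Proposition 5.2 and Lemma 4.3(b), each round succeeds with conditional probability at least $7c_3/8$. The conditional probability that it fails after more than $j_0+m$ steps is at most $8^{-m}$. So for a small constant $\kappa>0$, the duration $U$ of a round satisfies
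$$\mathbb E\big[e^{\kappa U};\text{ the round fails}\ \big|\ \text{the past}\big]\le1-c_3/2.$$
Summing over the number of failures shows that the total duration $S$ of the failed rounds has $\mathbb Ee^{\kappa S}\le2/c_3$.

If $\zeta^A<\infty$, the successful round ends by extinction, and so $\zeta^A\le2T(S+j_0)$. Thus
$$\sup_{A\text{ finite}}\mathbb P(t<\zeta^A<\infty)\le Ce^{-c\varepsilon t}.$$
For $t\ge1/\varepsilon$, the Markov property at time $1/\varepsilon$ and (3.6) give
$$\mathbb P(t<\zeta<\infty)\le C\varepsilon e^{-c\varepsilon t}\le\frac{C'}t\,e^{-c\varepsilon t/2}.$$
For $t\le1/\varepsilon$, the required bound follows directly from (3.6). $\blacksquare$

## 6. Proof of Theorem 2.3

Let $t\in[1/\varepsilon,2/\varepsilon]$. Apply Lemma 5.1 to the paths ending at a given $x$, and sum over $|x|\ge\sqrt t$. By (3.3) and (G2),
$$\sum_{|x|\ge\sqrt t}\mathbb P(x\in\xi_t,\ \zeta<\infty)\ge c\Big(\sum_{|x|\ge\sqrt t}\tau_t(x)-e^{-Mt/2}\Big)\ge c'.$$
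Multiplying by $t^{k/2}$ and integrating over $t$ proves the lower bound.

For the upper bound, let $\rho(A)=\mathbb P(\zeta^A<\infty)$. We claim that for all $Q$ and all finite $A$,
$$F_Q(A)\sqrt{\rho(A)}\le C/\varepsilon.\tag{6.1}$$
This is clear if $F_Q(A)\le h_0$. Otherwise take $h=F_Q(A)\wedge H$. Then $h\ge h_0$, and $h\ge cF_Q(A)$ by (4.2). Lemma 4.3(b) with $N=1$ and $m=0$ gives $\rho(A)\le e^{-c\varepsilon F_Q(A)}$, and (6.1) follows.

Put $T'=T/(1+\varepsilon)$, so that $T'\ge1/\varepsilon$. By Harris's inequality and (3.1),
$$\int_{T'}^{2T'}\mathbb E\big[|\xi_s^A\cap Q|;\ \zeta^A<\infty\big]\,ds\le CT\,F_Q(A)\,\rho(A).$$
For $t\ge T'$, apply this with $A=\xi_t$. Using (6.1), the Cauchy–Schwarz inequality, (3.6) and Theorem 2.2, we obtain for every block $Q$
$$
\begin{aligned}
\int_{t+T'}^{t+2T'}\mathbb E\big[|\xi_s\cap Q|;\ \zeta<\infty\big]\,ds&\le\frac{CT}\varepsilon\,\mathbb E\big[\sqrt{\rho(\xi_t)};\ \zeta>t\big]\\
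&\le\frac{CT}\varepsilon\sqrt{\mathbb P(\zeta>t)\,\mathbb P(t<\zeta<\infty)}\\
&\le CTe^{-c_4\varepsilon t}.
\end{aligned}\tag{6.2}
$$

Let $B\ge1$ and $\alpha>k$. We use (6.2) on the $O(B^d)$ blocks that meet $\{|x|\le BR\}$, and (3.1) and (G1) elsewhere. This gives
$$\int_{t+T'}^{t+2T'}\sum_x|x|^k\,\mathbb P(x\in\xi_s,\ \zeta<\infty)\,ds\le TR^k\Big(CB^{d+k}e^{-c_4\varepsilon t}+C_\alpha e^{4\varepsilon t}B^{k-\alpha}\Big).$$
Take $B=\exp\big(c_4\varepsilon t/(2d+2k)\big)$, and then take $\alpha$ to be a large constant. The right side becomes at most $CTR^ke^{-c_4\varepsilon t/2}$.

Summing over $t=T',2T',\dots$ bounds the contribution of times $s\ge2T'$ by $CTR^k$. The times $s\le2T'$ also contribute at most $CTR^k$, by (3.1) and (G1). Since $TR^k\asymp\varepsilon^{-1-k/2}$, the proof is complete. $\blacksquare$

## 7. Proof of Theorem 2.4

Let $n\ge c_0/\varepsilon$, so that $n\ge R$ for small $\varepsilon$. The box $B_n$ contains a cubic grid of $N=\lfloor n/R\rfloor^d$ blocks, all of which are $H$-good for $B_n$.

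List these blocks layer by layer so that consecutive ones are adjacent, starting in the bottom layer and ending in the top layer. Extend the list straight down from its first block and straight up from its last. Lemma 4.3(b), with $h=H$ and $m=0$, gives
$$\mathbb P(\zeta^{B_n}<\infty)\le e^{-aHN/15}\le e^{-c\varepsilon^2n^d}.$$

For the lower bound, let $s=1/\varepsilon$. By duality and (3.6), the expected number of points of $\xi_s^{B_n}$ within distance $n$ of $B_n$ is at most $C\varepsilon n^d$. By additivity, (3.1) and (G1), the expected number of its other points is at most
$$n^d\cdot Cs/n^2\le C\varepsilon n^d.$$
Letting $t\to\infty$ in (3.2) and using (3.6), we conclude that
$$\mathbb P(\zeta^{B_n}<\infty)\ge(1-C\varepsilon)^{C\varepsilon n^d}\ge e^{-C'\varepsilon^2n^d}.\qquad\blacksquare$$
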